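\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{ex}[prop]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Kum}{\mathrm{Kum}}
\newcommand{\OG}{\mathrm{OG}}

\title{Hyperk\"ahler manifolds, tight spherical designs\\ and Conway's groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach a tight spherical design to each of five deformation types of hyperk\"ahler manifolds. O'Grady's two manifolds correspond to $E_8$ and to the Leech lattice, and fourfolds of $K3^{[2]}$ type correspond to the $276$ equiangular lines. The design determines the Riemann--Roch polynomial and governs Lagrangian projective spaces. Every finite group of symplectic birational maps of a projective fourfold of $K3^{[2]}$ type lies in $Co_3$ and acts on $H^4$ as it does on the $276$ lines. It acts regularly on a model whose singular points correspond to the lines orthogonal to its fixed space. An analogous result in dimension ten gives a symplectic variety with $11781$ isolated singular points and an action of $M_{22}$.
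\end{abstract}

\section{Introduction}
A bimeromorphic self-map of a hyperk\"ahler manifold is called symplectic when it fixes the holomorphic $2$-form. All our hyperk\"ahler manifolds are compact and irreducible.

Mukai \cite{muk} showed that a finite symplectic group of a $K3$ surface lies in $M_{23}$, and that it acts on the rational cohomology as it does on the $24$ points of the Steiner system. Mongardi \cite{mon} found that in $K3^{[2]}$ type such a group lies in Conway's group $Co_1$. Later Huybrechts \cite{huy}, H\"ohn and Mason \cite{hm} and Fu, Wang and Zheng \cite{fwz} turned this into a classification for $K3^{[n]}$ type. Marquand and Muller \cite{mm} treated birational maps of O'Grady's tenfolds. In these works the Leech lattice is an auxiliary object which receives the co-invariant lattice. Our aim is to recognise it, together with its relatives, in the manifold itself, and to find what replaces Mukai's $24$ points.

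Let $X$ be a hyperk\"ahler manifold of dimension $2n\geq4$, with Beauville--Bogomolov form $q$, and put $d=b_2(X)$. There is a polynomial
\[
\mathrm{RR}_X(x)=A_0x^n+A_1x^{n-1}+\dots+A_n,\qquad A_0,A_1>0,\quad A_n=n+1,
\]
such that $\chi(X,\mathcal L)=\mathrm{RR}_X(q(\mathcal L))$ for all line bundles $\mathcal L$. We set
\[
\kappa=\frac{A_1}{nA_0},\qquad R_X(t)=\mathrm{RR}_X\bigl(\kappa(t-1)\bigr).
\]
The polynomial $R_X$ does not depend on the scaling of $q$, and $R_X(1)=n+1$.

A finite subset $D$ of a sphere in $\R^d$ is a \emph{$(2n+1)$-design} if every polynomial of degree at most $2n+1$ has the same average on $D$ and on the sphere. Such a set has at least $2\binom{d+n-1}{n}$ elements, and it is \emph{tight} if equality holds. By the \emph{cosines} of $D$ we mean the cosines of the angles between non-proportional elements. We call $X$ \emph{tight} if the roots of $R_X$ are the cosines of a tight $(2n+1)$-design in $\R^{d}$.

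\begin{thm}\label{thm:five}
Let $X$ be a hyperk\"ahler manifold of dimension $2n\geq4$.
\begin{enumerate}
\item If the deformation type of $X$ appears in Table \ref{tab}, then $X$ is tight, with the design given there.
\item If $X$ is tight, of any deformation type, then $c_2(X)\in\Sym^2H^2(X,\Q)$ and $(n,d,R_X)$ is given by a row of Table \ref{tab}.
\item If $X$ is of known deformation type and $c_2(X)\in\Sym^2H^2(X,\Q)$, then its type appears in Table \ref{tab}.
\end{enumerate}
\end{thm}

\begin{table}[ht]
\caption{Tight manifolds. A lattice stands for its set of minimal vectors. In each row the vectors of $D$ have square $\kappa/2$.}\label{tab}
\medskip
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
Type & $n$ & $d$ & $\kappa/2$ & Roots of $R_X$ & Design $D$ & $|D|$ & $\mathrm{Aut}(D)$\\ \hline
$\Kum_2$ & 2 & 7 & $3/2$ & $\pm\frac13$ & $E_7^\vee$ & 56 & $W(E_7)$\\ \hline
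$K3^{[2]}$ & 2 & 23 & $5/2$ & $\pm\frac15$ & 276 equiangular lines & 552 & $2\times Co_3$\\ \hline
$\OG6$ & 3 & 8 & $2$ & $0,\pm\frac12$ & $E_8$ & 240 & $W(E_8)$\\ \hline
$K3^{[3]}$ & 3 & 23 & $3$ & $0,\pm\frac13$ & shorter Leech lattice & 4600 & $2\times Co_2$\\ \hline
$\OG10$ & 5 & 24 & $4$ & $0,\pm\frac14,\pm\frac12$ & Leech lattice & 196560 & $Co_0$\\ \hline
\end{tabular}
\end{table}

These five designs are all the known tight designs of odd strength at least $5$ in dimension at least $4$. The five deformation types had already been singled out, through the condition on $c_2$, by Beckmann and Song \cite{bs}. Part 3 is theirs, and the match with designs is what we add. Engel and Marquand \cite{em} have announced that every hyperk\"ahler manifold with $b_2\geq5$ is of known type. Granting this, a manifold with $b_2\geq5$ is tight exactly when $c_2\in\Sym^2H^2$. None of our proofs uses their announcement.

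Theorem \ref{thm:five} is numerical. The next result gives it geometric content: the role of the vectors of $D$ is played by classes of lines in Lagrangian projective spaces. We use $q$ to view $H_2(X,\R)$ as $H^2(X,\R)$, and we define $c$ by $\int\alpha^{2n}=(2n-1)!!\,c\,q(\alpha)^n$.

\begin{thm}\label{thm:planes}
Let $X$ be of a type in Table \ref{tab}. Let $P,P'\subset X$ be submanifolds isomorphic to $\PP^n$, with line classes $\ell,\ell'$. Then $q(\ell)=q(\ell')=-\kappa/2$. Put $t=-2q(\ell,\ell')/\kappa$. The orthogonal projections of $[P]$ and $[P']$ to $\Sym^nH^2(X,\Q)$ have intersection number $(-1)^nR_X(t)/c^2$.

For $K3^{[2]}$, $K3^{[3]}$ and $\OG10$ type we have $[P]\cdot[P']=(-1)^nR_X(t)$, and $P$ is disjoint from $P'$ if and only if $t$ is a cosine of $D$.
\end{thm}

The square of $\ell$ and the class of $P$ were computed for $K3^{[2]}$ and $K3^{[3]}$ type in \cite{ht,hht}. A general formula for the projection of $[P]$ is due to Song, see \cite[Section 4.2]{obe}. The new point is that this projection is the reproducing kernel of design theory. The proof reads Fujiki's relation as an integral over a sphere, an idea found in Kapfer \cite{kap}. Chebyshev polynomials occur in $\mathrm{RR}_X$ in work of Nieper-Wi\ss kirchen and Jiang, see \cite{dj}.

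Our main result on groups is the following. We write $S_G(X)$ for the orthogonal complement of the $G$-invariant part of $H^2(X,\Z)$.

\begin{thm}\label{thm:groups}
Let $G$ be a finite group of symplectic bimeromorphic maps of $X$, and let $S=S_G(X)$. Suppose that $X$ is of $K3^{[2]}$ type, or that $X$ is of $\OG10$ type and $S$ is primitive in $H^2(X,\Z)^\vee$. Then there are an embedding of $G$ in $Co_3$, respectively $Co_0$, and a $G$-equivariant linear isomorphism $\iota\colon H_2(X,\R)\to\R^d$, isometric on $(S_\R,-q)$, with the following properties.
\begin{enumerate}
\item The $G$-module $\Sym^nH^2(X,\R)$ is isomorphic to the space of functions $f\colon D\to\R$ with $f(-x)=(-1)^nf(x)$. In particular, for $K3^{[2]}$ type, $H^4(X,\R)$ is the permutation module on the $276$ lines.
\item If $X$ is projective, then some hyperk\"ahler birational model of $X$ has a small contraction onto a normal projective variety $Y$ on which $G$ acts regularly. The exceptional locus is a disjoint union of copies of $\PP^n$. Taking line classes and applying $\iota$ gives a $G$-equivariant bijection
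\[
\mathrm{Sing}(Y)\longrightarrow\{x\in D\ :\ x\perp(\R^d)^G\}/\pm1 .
\]
\end{enumerate}
\end{thm}

The hypothesis for $\OG10$ holds whenever $\det S$ is prime to $3$. For that type the embedding in $Co_0$ is known \cite{mm}. Marquand \cite{mar} constructs singular models on which such groups act. She determines their singularities for involutions with $S\cong E_8(-2)$, where there are $120$ points, and we use this case as an input.

We end with an example. The birational action in it is covered by the classification of \cite{mm}; our contribution is the description of the variety.

\begin{thm}\label{thm:m22}
There is a complex projective symplectic tenfold with a faithful symplectic action of the Mathieu group $M_{22}$ and exactly $11781$ singular points. It has a resolution of $\OG10$ type with fibre $\PP^5$ over each of them. On any manifold of $\OG10$ type, a family of pairwise disjoint $\PP^5$'s whose line classes span a negative definite space has at most $15525$ members.
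\end{thm}

Let us say what we do not prove. We do not construct a manifold from its design, and we do not know whether the bound $15525$ is sharp. We do not settle the existence of manifolds with $b_2\leq4$, even when $c_2\in\Sym^2H^2$. Moreover $q$ has three positive directions, so a single manifold shows only sections of $D$ of codimension at least $3$.

Section \ref{sec:lattices} contains the proof of Theorem \ref{thm:five} and the lattice theoretic part of Theorem \ref{thm:groups}. In Section \ref{sec:planes} we study Lagrangian projective spaces and prove Theorems \ref{thm:planes} and \ref{thm:groups}. Section \ref{sec:m22} is devoted to the example.

\section{Lattice theory}\label{sec:lattices}
We refer to \cite{nik} for discriminant forms, to \cite{cs} for the Leech lattice and to \cite{dgs} for designs. The discriminant group of an even lattice $M$ is $A_M=M^\vee/M$. It carries a quadratic form $q_M$, and $l(A_M)$ is its minimal number of generators. The Leech lattice $\Lambda$ is taken positive definite.

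\subsection{Tight designs}
Let $G_{n,d}$ be the monic multiple of the Gegenbauer polynomial $C_n^{d/2}$. We have
\begin{equation}\label{geg}
G_{n,d}(t)=t^n-\frac{\binom n2}{d+2n-2}\,t^{n-2}+\frac{3\binom n4}{(d+2n-2)(d+2n-4)}\,t^{n-4}-\cdots
\end{equation}
and
\begin{equation}\label{lead}
C_n^{d/2}=\frac{d(d+2)\cdots(d+2n-2)}{n!}\,G_{n,d}.
\end{equation}
The following facts are due to Delsarte, Goethals and Seidel \cite{dgs} and to Bannai and Damerell \cite{bd}; see also \cite{bmv}.

\begin{lem}\label{lem:designs}
Let $d\geq3$ and $n\geq2$.
\begin{enumerate}
\item On the unit sphere of $\R^d$, with its probability measure, the space of forms of degree $n$ has reproducing kernel $C_n^{d/2}(x\cdot y)$.
\item A tight $(2n+1)$-design in $\R^d$ is stable under $-1$, and its cosines are the roots of $G_{n,d}$.
\item If such a design exists, then one of the following holds: $n=2$, and $d=3$ or $d+2$ is an odd square; $n=3$ and $d=3m^2-4$ for an integer $m$; $n=5$ and $d=24$.
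\item The sets $D$ of Table \ref{tab} are tight $(2n+1)$-designs.
\end{enumerate}
\end{lem}

By \cite[Theorem 1.1]{bs}, the class $c_2(X)$ lies in $\Sym^2H^2$ if and only if
\begin{equation}\label{bs}
1-\frac{2nA_0A_2}{(n-1)A_1^2}=\frac1{d+2n-2}.
\end{equation}
Expanding the definition of $R_X$ gives
\begin{equation}\label{expand}
\frac{R_X(t)}{A_0\kappa^n}=t^n-\binom n2\left(1-\frac{2nA_0A_2}{(n-1)A_1^2}\right)t^{n-2}+\cdots.
\end{equation}
The Riemann--Roch polynomials of the known types are listed in \cite{rio}. In our notation they read
\begin{equation}\label{known}
R_X(t)=c\binom{(\kappa t+n-1)/2}{n}=\frac{c\,(\kappa/2)^n}{n!}\prod_{j=0}^{n-1}\Bigl(t-\frac{n-1-2j}{\kappa}\Bigr).
\end{equation}
Here $(c,\kappa)=(1,n+3)$ for $K3^{[n]}$ and $\OG10$ type, and $(c,\kappa)=(n+1,n+1)$ for $\Kum_n$ and $\OG6$ type.

\begin{proof}[Proof of Theorem \ref{thm:five}]
By \eqref{geg} we have
\[
G_{2,7}=t^2-\tfrac19,\quad G_{2,23}=t^2-\tfrac1{25},\quad G_{3,8}=t^3-\tfrac14t,\quad G_{3,23}=t^3-\tfrac19t,
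\]
\[
G_{5,24}=t^5-\tfrac5{16}t^3+\tfrac1{64}t=t\,(t^2-\tfrac1{16})(t^2-\tfrac14).
\]
Comparing with \eqref{known} we find, in each row of Table \ref{tab},
\begin{equation}\label{match}
R_X=\frac{c\,(\kappa/2)^n}{n!}\,G_{n,d}.
\end{equation}
Together with Lemma \ref{lem:designs} this proves part 1.

Now let $X$ be tight. Then $R_X$ is a multiple of $G_{n,d}$. By \eqref{geg} and \eqref{expand} equation \eqref{bs} holds, so $c_2\in\Sym^2H^2$. We have $d\leq23$ for $n=2$ by \cite{gua} and for $n=3$ by \cite{fwwz}. Hence Lemma \ref{lem:designs} leaves only the five pairs $(n,d)$ of the table and $(2,3)$. Each pair determines $R_X$, because $R_X(1)=n+1$.

Suppose that $(n,d)=(2,3)$. Then $A_2=3$, and \eqref{bs} gives $A_1^2/A_0=15$. By \cite[Corollary 2.7]{bs} the Euler number of $X$ is
\[
144\Bigl(7A_2-\frac{3A_1^2}{2A_0}\Bigr)=-216.
\]
Salamon's relation $b_3+b_4=46+10b_2$ (see \cite{gua}) gives $b_3+b_4=76$. So the Euler number $8-2b_3+b_4$ is at least $-144$, a contradiction. This proves part 2.

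Finally, the coefficient of $t^{n-2}$ in the product in \eqref{known} is $-n(n^2-1)/(6\kappa^2)$. So for a known type \eqref{bs} is equivalent to
\begin{equation}\label{kappa}
(n+1)(d+2n-2)=3\kappa^2.
\end{equation}
For $K3^{[n]}$ type this says $(n-2)(n-3)=0$, and for $\Kum_n$ type it says $n=2$.
\end{proof}

\subsection{Leech couples and the 276 lines}
In this subsection $L$ is the lattice $H^2(X,\Z)$ for $K3^{[2]}$ or $\OG10$ type, that is,
\[
U^3\oplus E_8(-1)^2\oplus(-2)\qquad\text{or}\qquad U^3\oplus E_8(-1)^2\oplus A_2(-1).
\]
A \emph{line vector} is an element $\ell\in L^\vee$ with $q(\ell)=-\kappa/2$. In the first case the line vectors are the halves of the vectors of square $-10$ and divisibility $2$. In the second case they are the vectors of $L$ of square $-4$.

Following \cite{mon}, with the opposite sign, a \emph{Leech couple} $(M,G)$ is an even positive definite lattice $M$ without vectors of square $2$, together with a group $G\subset O(M)$ which has no nonzero invariant vector and acts trivially on $A_M$. The next lemma was stated by Gaberdiel, Hohenegger and Volpato \cite{ghv}, and a complete proof is in \cite{zhe}.

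\begin{lem}\label{lem:ghv}
If $(M,G)$ is a Leech couple and $\mathrm{rank}(M)+l(A_M)\leq24$, then $M$ has a primitive embedding in $\Lambda$.
\end{lem}

In this situation $G$ extends to $\Lambda$ by the identity on $M^\perp$, and then $M^\perp=\Lambda^G$.

We also need two facts from \cite[Chapter 10]{cs}. First, if $x\in\Lambda$ and $x^2\equiv2\pmod 4$, then $x+2\Lambda$ contains exactly one pair $\pm u$ of vectors of square $6$. Second, the stabiliser of such a vector $u$ is $Co_3$, and the design of the $276$ lines is
\[
D_u=\{y\in\Lambda_\R\ :\ y\perp u,\quad y+u/2\in\Lambda,\quad y^2=5/2\}.
\]

\begin{prop}\label{prop:lattice}
Let $G\subset O(L)$ be a finite group whose co-invariant lattice $S$ is negative definite and has no vector of square $-2$. In the $\OG10$ case suppose that $S$ is primitive in $L^\vee$. Then there are an embedding of $G$ in $Co_3$, respectively $Co_0$, and an equivariant isometry of $(S_\R,-q)$ onto the orthogonal complement of $(\R^d)^G$ in $\R^d$. It identifies the line vectors in $S_\R$ with the vectors of $D$ orthogonal to $(\R^d)^G$.
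\end{prop}
\begin{proof}
Let $s$ be the rank of $S$, and put $\widetilde S=S_\Q\cap L^\vee$. As $S$ is primitive in $L$, the projection $L^\vee\to S^\vee$ is onto. So $A_S$ is a quotient of $L^\vee/S$. Since $A_L$ is cyclic, it follows that
\begin{equation}\label{length}
l(A_S)\leq d-s+1,\qquad\text{and}\qquad l(A_S)\leq d-s\quad\text{if }\widetilde S=S.
\end{equation}
For $x\in L^\vee$ and $g\in G$ we have $gx-x\in\widetilde S$. In fact $gx-x\in S$: in the $\OG10$ case $\widetilde S=S$, and in the other case $G$ acts trivially on $A_L=\Z/2$. Hence $G$ acts trivially on $A_S$, and $(M,G)$ is a Leech couple for $M=S(-1)$.

By \eqref{length}, Lemma \ref{lem:ghv} applies in both cases. So $M\subset\Lambda$ is primitive, $G\subset Co_0$, and $T=\Lambda^G$ is the orthogonal complement of $M$. In the $\OG10$ case the line vectors in $S_\R$ are the vectors of square $4$ in $M=M_\R\cap\Lambda$, and we are done.

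For $K3^{[2]}$ type we must find a vector $u\in T$ of square $6$ such that $D_u\cap M_\R$ is the set of line vectors in $S_\R$. We then take $\R^{23}=u^\perp$.

Suppose first that $\widetilde S\neq S$, and view the coset $\widetilde S\setminus S$ as a coset $m+M\subset M^\vee$. All its elements have square $\frac12$ modulo $2$, and the line vectors are those of square $\frac52$. The vector $2m$ lies in $M$ and has square $2$ modulo $8$. Its class in $\Lambda/2\Lambda$ is $G$-invariant, because $gm-m\in M$. So $G$ preserves the pair $\pm u$ of vectors of square $6$ in this class.

If $gu=-u$ for some $g$, then $u\in M$. Therefore $u/2-m\in\Lambda\cap M_\Q=M$, which is impossible because $u/2$ has square $\frac32$. Thus $u\in T$. Since $m+u/2\in\Lambda$, a vector $y\in M_\R$ satisfies $y+u/2\in\Lambda$ if and only if $y\in m+M$. This is what we wanted.

Suppose now that $\widetilde S=S$, so that $S_\R$ contains no line vector. By \eqref{length},
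\[
l(A_T)=l(A_S)\leq23-s<\mathrm{rank}(T).
\]
Hence there are $a,b\in T$ with $a\cdot b$ odd. One of $a$, $b$, $a+b$ has square $2$ modulo $4$. Call it $x$, and choose $x'\in\{a,b\}$ with $x\cdot x'$ odd. The group $G$ preserves the pair $\pm u$ of vectors of square $6$ in $x+2\Lambda$. As $u\cdot x'$ is odd and $x'$ is invariant, no element of $G$ reverses $u$. So $u\in T$. For $y\in M_\R$ the number $(y+u/2)\cdot x'$ is not an integer, and therefore $D_u\cap M_\R$ is empty.
\end{proof}

\section{Lagrangian projective spaces}\label{sec:planes}
We first compute intersection numbers. We then use them to show that the projective spaces created by successive flops never meet.

\subsection{Intersection numbers}
Recall that $\Sym^nH^2(X,\C)$ embeds in $H^{2n}(X,\C)$ and that the intersection form is nondegenerate on it. We regard its elements as forms of degree $n$ on $H_2(X,\C)$. For $x\in H_2(X,\C)$ let $Z_x\in\Sym^nH^2(X,\C)$ be the class with $\int_XZ_xf=f(x)$ for every such form $f$.

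\begin{lem}\label{lem:kernel}
Let $X$ be any hyperk\"ahler manifold of dimension $2n\geq4$. If $q(x)=q(y)=s\neq0$ and $q(x,y)=st$, then
\[
Z_x\cdot Z_y=\frac{s^n}{c\,n!}\,G_{n,d}(t).
\]
\end{lem}
\begin{proof}
Identify $(H_2(X,\C),q)$ with $\C^d$ and its standard form. By homogeneity we may take $s=1$, and by Zariski density we may take $x$ and $y$ in the real unit sphere. Put $N=d(d+2)\cdots(d+2n-2)$. For a linear form $\alpha$, the average of $\alpha^{2n}$ on this sphere is $(2n-1)!!\,q(\alpha)^n/N$. Such powers span the forms of degree $2n$. So for every form $F$ of degree $2n$, the integral $\int_XF$ is $cN$ times the average of $F$.

By Lemma \ref{lem:designs}, the form $Z_x$ therefore restricts on the sphere to $y\mapsto C_n^{d/2}(x\cdot y)/(cN)$. Now use $Z_x\cdot Z_y=Z_x(y)$ and \eqref{lead}.
\end{proof}

Thus a tight design gives, over $\C$, an orthogonal basis of $\Sym^nH^2$ made of classes $Z_x$, one for each antipodal pair.

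\begin{proof}[Proof of Theorem \ref{thm:planes}]
Let $\mathfrak q\in\Sym^2H^2(X,\Q)$ be the dual of $q$. Since $c_2(X)$ lies in $\Sym^2H^2$, it equals $a\mathfrak q$ for some $a$, and by \cite[Section 2]{bs}
\[
\int c_2\,\alpha^{2n-2}=12\,(2n-2)!\,A_1\,q(\alpha)^{n-1},\quad
\int\mathfrak q\,\alpha^{2n-2}=\frac{d+2n-2}{2n-1}\,(2n)!\,A_0\,q(\alpha)^{n-1}.
\]
Hence $a=6\kappa/(d+2n-2)$, which is $2(n+1)/\kappa$ by \eqref{kappa}.

The submanifold $P$ carries no holomorphic $2$-form, so it is Lagrangian and its normal bundle is $\Omega_P$. If $H$ is its hyperplane class, then $c(T_X|_P)=(1-H^2)^{n+1}$, while $\mathfrak q|_P=q(\ell)H^2$. Thus $a\,q(\ell)=-(n+1)$, that is, $q(\ell)=-\kappa/2$.

We have $\int_Pf=f(\ell)$ for $f\in\Sym^nH^2$, so the projection of $[P]$ is $Z_\ell$. Lemma \ref{lem:kernel} and \eqref{match} give
\[
Z_\ell\cdot Z_{\ell'}=(-1)^nR_X(t)/c^2.
\]

Now let $c=1$, and put $z=[P]-Z_\ell$. This is a real class of type $(n,n)$, and
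\[
z^2=[P]^2-Z_\ell^2=(-1)^n(n+1)-(-1)^nR_X(1)=0.
\]
Choose a class $\omega$ in the positive cone of $H^{1,1}(X,\R)$ with $q(\omega,\ell)=0$. Then $\omega[P]=0$. The orthogonal projection to the subalgebra generated by $H^2$ commutes with multiplication by $\omega$, so $\omega z=0$.

The Hodge--Riemann relations hold for $\omega$, although it is not a K\"ahler class. Indeed $\mathfrak{so}(H^{1,1}(X,\R))$ acts on $H^*(X,\R)$ by derivations preserving the Hodge decomposition \cite[Section 2]{gklr}, and the corresponding connected group is transitive on the rays of the positive cone. Hence $z=0$, and $[P]\cdot[P']=(-1)^nR_X(t)$.

If $P$ and $P'$ are disjoint, it follows that $R_X(t)=0$. Conversely, let $R_X(t)=0$. Then $t\neq\pm1$, so $\ell$ and $\ell'$ are not proportional. The class of a curve in $P\cap P'$ would be a positive multiple of both, so $P\cap P'$ is finite. Each of its points contributes positively to $[P]\cdot[P']=0$. Therefore it is empty.
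\end{proof}

\subsection{Contractions}
From now on $X$ is of $K3^{[2]}$ or $\OG10$ type. We use the following known facts.
\begin{itemize}
\item The monodromy group is $O^+(L)$, and $\mathrm{Bir}(X)$ acts faithfully on $L$ \cite{mark,ono,mw}.
\item The wall divisors are the primitive $(1,1)$-classes with the following square and divisibility \cite{mon2,mo}. For $K3^{[2]}$ type: square $-2$, or $(-10,2)$. For $\OG10$ type: $(-2,1)$, $(-6,3)$, $(-4,1)$ or $(-24,3)$. We call those of square $-2$ or $-6$ \emph{exceptional}.
\item The orthogonal hyperplanes, or walls, are locally finite in the positive cone. The exceptional walls cut it into chambers, which are permuted transitively by a group of Hodge monodromy operators. Let $\mathcal F$ be the one containing the K\"ahler cone. The other walls cut $\mathcal F$ into the K\"ahler cones of the hyperk\"ahler manifolds bimeromorphic to $X$. A Hodge monodromy operator comes from $\mathrm{Bir}(X)$ if and only if it preserves $\mathcal F$ \cite{mark,mon2}.
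\end{itemize}

\begin{lem}\label{lem:one}
Let $X$ be projective, and let $\ell\in\NS(X)_\Q$ be a line vector which is positive on ample classes and defines a facet of the nef cone. Then the exceptional locus of the contraction $X\to\overline X$ of this facet is a single $\PP^n$, with line class $\ell$. The model on the other side of the facet is its Mukai flop.
\end{lem}
\begin{proof}
The contraction is small, since the wall is not exceptional. By Theorem \ref{thm:planes}, every contracted $\PP^n$ has line class $\ell$, and two of them cannot be disjoint.

We make one local remark. Suppose that a symplectic singularity has a small resolution with exceptional set $\PP^n$. It is rational, so its analytic class group is $H^2(\PP^n,\Z)=\Z$. A small projective modification is the relative Proj of the section algebra of a Weil divisor class. So there are just two nontrivial ones, the given resolution and its Mukai flop. It therefore suffices to show that $\overline X$ has a single singular point, of this kind.

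For fourfolds the exceptional locus is a disjoint union of planes by \cite{ww}, so we are done. For $\OG10$ type we argue by deformation. By \cite[Theorem 1.1]{mar}, some projective manifold $X'$ of this type has a contraction whose exceptional locus is a disjoint union of $\PP^5$'s. Take an extremal ray of it. Its contraction $X'\to\overline X{}'$ collapses exactly one $\PP^5$, whose line class $\ell'$ is a line vector.

By Eichler's criterion the line vectors form a single orbit of $O^+(L)$. So we can mark $X$ and $X'$, in the same component of the moduli space, in such a way that $\ell=\ell'$. The small deformations of $X$ and $X'$ on which $\ell$ stays of Hodge type blow down to locally trivial deformations of $\overline X$ and $\overline X{}'$ \cite[Proposition 4.5]{bl}. Their periods fill two open subsets of the period domain of $\ell^\perp$. The stabiliser of $\ell$ in $O^+(L)$ acts ergodically on this domain, by Moore's theorem (see \cite{ver}). So after changing one marking the two open sets meet.

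Take a very general common period. The two corresponding manifolds have Picard rank one. For both, the K\"ahler cone is the half of the positive cone on which $\ell$ is positive. By the Torelli theorem they are isomorphic. Both blow-downs are K\"ahler, and each is obtained by contracting all curves, so they are isomorphic too. By local triviality, $\overline X$ has the same singularities as $\overline X{}'$.
\end{proof}

\begin{prop}\label{prop:contraction}
Let $X$ be projective and let $h$ be a nef and big divisor class. Suppose that every wall divisor orthogonal to $h$ is a multiple of a line vector, and let $\pm\ell_1,\dots,\pm\ell_N$ be these line vectors. Then the exceptional locus of the contraction defined by $h$ is a disjoint union of $N$ copies of $\PP^n$. Their line classes are $\ell_1,\dots,\ell_N$, up to sign.
\end{prop}
\begin{proof}
The $\ell_i$ lie in the negative definite space $h^\perp\subset\NS(X)_\R$, which contains no integral class of square $-2$. Let $i\neq j$.

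For $K3^{[2]}$ type we have $\ell_i\pm\ell_j\in L$ and $|q(\ell_i,\ell_j)|\in\{\frac12,\frac32\}$. The value $\frac32$ would make one of $\ell_i\pm\ell_j$ a class of square $-2$. For $\OG10$ type we have $|q(\ell_i,\ell_j)|\in\{0,1,2,3\}$, and $3$ is excluded in the same way. In both cases
\begin{equation}\label{cos}
-2q(\ell_i,\ell_j)/\kappa\ \text{ is a cosine of }D.
\end{equation}

Fix an ample class $a$ and choose the signs so that $q(a,\ell_i)>0$. Take a general $b\in\NS(X)_\R$, then a large $\tau_0$, and then a small $\varepsilon>0$. The segment
\[
h+\varepsilon(b+\tau a),\qquad-\tau_0\leq\tau\leq\tau_0,
\]
stays in $\mathcal F$. It crosses each wall $\ell_i^\perp$ once, at distinct times, and meets no other wall. We number the $\ell_i$ in the order of crossing. The segment passes through the ample cones of models $X_0,\dots,X_N=X$. By Lemma \ref{lem:one}, the map $X_{i-1}\dashrightarrow X_i$ is the Mukai flop of a projective space $Q_i$ with line class $-\ell_i$. It creates a projective space $P_i$ with line class $\ell_i$.

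Suppose that $P_1,\dots,P_{i-1}$ survive in $X_{i-1}$ and are pairwise disjoint. By \eqref{cos} and Theorem \ref{thm:planes} they do not meet $Q_i$. So they survive in $X_i$, with the same line classes, and do not meet $P_i$. By induction $X$ contains disjoint projective spaces $P_1,\dots,P_N$, and $X_0$ is their simultaneous flop. All of them are contracted by $h$.

It remains to see that nothing else is contracted. Let $p\colon W\to X$ be the blow-up of the $P_i$, with exceptional divisors $E_i$, and let $p_0\colon W\to X_0$ be the other blow-down. For every divisor class $\alpha$ we have
\[
p_0^*\alpha=p^*\alpha+\sum_iq(\alpha,\ell_i)E_i.
\]
Let $C\subset X$ be an irreducible curve with $h\cdot C=0$ which lies in no $P_i$, and let $\widetilde C\subset W$ be its strict transform. Then
\[
p_0^*(h-\varepsilon a)\cdot\widetilde C=-\varepsilon\Bigl(a\cdot C+\sum_iq(a,\ell_i)\,E_i\cdot\widetilde C\Bigr)<0.
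\]
This is absurd, since $h-\varepsilon a$ is ample on $X_0$ for small $\varepsilon$.
\end{proof}

\subsection{Finite symplectic groups}
\begin{proof}[Proof of Theorem \ref{thm:groups}]
The group $G$ acts faithfully on $L$ and preserves the convex cone $\mathcal F$. By averaging, it fixes a class $\omega\in\mathcal F$. The lattice $S$ is orthogonal to $\omega$ and to the symplectic form. Hence it is negative definite, lies in $\NS(X)$, and contains no exceptional wall divisor.

Proposition \ref{prop:lattice} now gives the embedding of $G$ and the map $\iota$ on $S_\R$. We extend $\iota$ by any linear isomorphism between the invariant subspaces, which have the same dimension.

A real form $f$ of degree $n$ which vanishes on $D$ is zero, because $f^2$ then has average zero on the sphere. So restriction to $D$ embeds the forms of degree $n$ in the space of functions with $f(-x)=(-1)^nf(x)$. By tightness both spaces have dimension $|D|/2$. This proves part 1, since $H^4=\Sym^2H^2$ for $K3^{[2]}$ type.

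Let $X$ be projective. Averaging an ample class shows that $\mathcal F$ meets $\NS(X)^G_\R$. By local finiteness we can choose an integral class $h$ in this intersection which lies only on walls containing all of $\NS(X)^G_\R$. The wall divisors orthogonal to $h$ are then exactly those in $S$. None is exceptional. In the $\OG10$ case none has divisibility $3$, because $S$ is primitive in $L^\vee$. So they are all multiples of line vectors.

Replace $X$ by a birational model on which $h$ is nef, and put
\[
Y=\mathrm{Proj}\bigoplus_{k\geq0}H^0(X,kh).
\]
The elements of $G$ are isomorphisms in codimension one and fix $h$, so they act regularly on $Y$. By Proposition \ref{prop:contraction}, the exceptional locus of $X\to Y$ consists of disjoint copies of $\PP^n$, one for each pair $\pm\ell$ of line vectors in $S_\R$. Their images are distinct because fibres are connected, and singular because the contraction is small. Proposition \ref{prop:lattice} gives the required bijection.

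The bijection is equivariant. Indeed, if a singular point corresponds to $\pm\ell$, then the divisor classes which are $\Q$-Cartier at that point are those orthogonal to $\ell$.
\end{proof}

\begin{ex}
The automorphism of order $11$ constructed in \cite{mon} has a co-invariant lattice of rank $20$. So it has trace $1$ on $H^2$, and trace $1$ on $H^4=\Sym^2H^2$. It therefore fixes exactly one of the $276$ lines. Its Lefschetz number is $5$, in agreement with the five fixed points found there.
\end{ex}

\section{$M_{22}$ acting on a symplectic tenfold}\label{sec:m22}
We use the standard coordinates on $\Lambda$, in which the square of $(x_1,\dots,x_{24})$ is $\frac18\sum x_i^2$. The minimal vectors have three shapes \cite[Chapter 10]{cs}:
\[
(\pm4^2,0^{22}),\qquad(\pm2^8,0^{16}),\qquad(\mp3,\pm1^{23}).
\]
All vectors of the first shape occur. Those of the second shape are supported on an octad and have an even number of minus signs.

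\begin{proof}[Proof of Theorem \ref{thm:m22}]
Let $G=M_{22}\subset M_{24}$ be the pointwise stabiliser of the first two coordinates. The lattice $T=\Lambda^G$ has rank $3$ and contains the vectors $(4,4,0^{22})$, $(4,-4,0^{22})$ and $(-3,1,1^{22})$. Their Gram matrix is
\[
\begin{pmatrix}4&0&-1\\0&4&-2\\-1&-2&4\end{pmatrix},
\]
of determinant $44$. They form a basis of $T$, because an even lattice of odd rank cannot have determinant $11$. The matrix has minors $16$ and $15$ of order two, so $A_T\cong\Z/44$. Hence $M=T^\perp$ has rank $21$ and $A_M\cong\Z/44$, and $G$ acts trivially on $A_M$.

A vector of $\Lambda$ lies in $M$ exactly when $x_1=x_2=0$ and $\sum x_i=0$. There are $22\cdot21=462$ such minimal vectors of the first shape, and none of the third. The number of octads avoiding two given points is $759-2\cdot253+77=330$, and each contributes $\binom84=70$ vectors. So $M$ has
\[
462+330\cdot70=23562=2\cdot11781
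\]
vectors of square $4$.

Let $L$ be the $\OG10$ lattice and put $S=M(-1)$. The form $q_M\oplus q_L$ lives on a cyclic group and has signature $21-18=3$ modulo $8$. By \cite[Corollary 1.10.2]{nik} it is the discriminant form of an even positive definite lattice $K$ of rank $3$. Gluing $S$ and $K$ along $A_S$ gives an even lattice of signature $(3,21)$ with discriminant form $q_L$. It is isometric to $L$ by \cite[Corollary 1.13.3]{nik}.

We extend $G$ to $L$ by the identity on $K$, so that $G\subset O^+(L)$ has co-invariant lattice $S$. If $x\in S_\Q\cap L^\vee$, then $3x$ and $44x$ both lie in $S$. Hence $S$ is primitive in $L^\vee$.

Choose a nonzero $h\in K$ and a nonzero isotropic vector $\sigma\in K_\C$ orthogonal to $h$. By surjectivity of the period map there is a marked manifold $X$ of $\OG10$ type with period $\sigma$. It is projective because $q(h)>0$. After a change of sign, $h$ lies in its positive cone.

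The orthogonal complement of $h$ in $\NS(X)$ is $S$, which contains no exceptional wall divisor. After changing the marking by a Hodge monodromy operator, we may thus assume that $h\in\mathcal F$. Then $G$ fixes $\sigma$ and preserves $\mathcal F$, so it is a group of symplectic birational maps of $X$. Theorem \ref{thm:groups} yields the variety $Y$. It has one singular point for each pair of minimal vectors of $M$.

For the last assertion, consider $N$ pairwise disjoint $\PP^5$'s whose line classes span a negative definite space. This space has dimension at most $21$. By Theorem \ref{thm:planes} we obtain $N$ unit vectors $x_i\in\R^{21}$ whose mutual products are roots of
\[
f(t)=t^2\,(t^2-\tfrac1{16})(t^2-\tfrac14)=G_{6,19}+\tfrac{95}{464}\,G_{4,19}+\tfrac7{960}\,G_{2,19}+\tfrac1{22080}.
\]
The $G_{k,19}$ are the zonal spherical functions in $\R^{21}$, up to positive factors. So $\sum_{i,j}G_{k,19}(x_i\cdot x_j)\geq0$ for all $k$, see \cite{dgs}. It follows that
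\[
\tfrac{45}{64}\,N=\sum_{i,j}f(x_i\cdot x_j)\geq\frac{N^2}{22080},
\]
and therefore $N\leq15525$.
\end{proof}

\end{document}
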